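\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{ass}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\def\QQ{\mathbb Q}\def\ZZ{\mathbb Z}\def\FF{\mathbb F}\def\PP{\mathbb P}
\def\HH{\mathcal H}\def\gg{\mathfrak g}
\def\PSL{\mathrm{PSL}}\def\PGL{\mathrm{PGL}}\def\GL{\mathrm{GL}}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Gal}{Gal}

\begin{document}
\title{On Fermat's Last Theorem over totally real cubic, quintic and other fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the asymptotic Fermat's Last Theorem over every totally real field of degree $3$ or $5$. We also prove it over every totally real field having a prime of norm $2$ and a prime above $3$ whose ramification index is divisible by neither $4$ nor $9$. There is no condition on class numbers, on $S$-units or on the residue class of the exponent. The proof combines the modular method for a three-dimensional Frey representation with quadratic reciprocity over $K(\zeta_p)$.
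\end{abstract}
\maketitle

\section{Introduction}

Let $K$ be a totally real field and $p$ a prime. A solution $(a,b,c)\in K^3$ of
\begin{equation}\label{fermat}
x^p+y^p+z^p=0
\end{equation}
is \emph{non-trivial} if $abc\ne0$. The \textbf{asymptotic Fermat's Last Theorem} over $K$ asserts that there is no such solution for large $p$. We never assume that solutions are primitive. We write $2\mid abc$ if the valuations of $a,b,c$ at some prime above $2$ are not all equal.

Freitas and Siksek \cite{FS} gave a criterion for this statement in terms of an $S$-unit equation, and Freitas, Kraus and Siksek \cite{FKS} verified it for several families of fields. Freitas and Kraus \cite{FK} recently treated almost all real quadratic fields. Solutions of the $S$-unit equation can give elliptic curves that obstruct the method. For $\QQ(\sqrt5)$ and $\QQ(\sqrt{17})$, Chen, Efemwonkieke and Sun \cite{CES} got around these curves by quadratic reciprocity, for $p$ in certain residue classes.

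Dieulefait and Golfieri Madriaga \cite{DG} assume that $K(\sqrt{-3})$ has odd class number and that some prime of norm $3$ has odd ramification index. They prove that \eqref{fermat} then has no non-trivial primitive solution for large $p\equiv2\pmod3$. Their examples are the fields $\QQ(\zeta_{3^n})^+$ and twelve cubic fields.

We treat all large $p$ and all solutions. Our condition at $3$ is the following.

\begin{ass}\label{ass}
Some prime of $K$ above $3$ has ramification index divisible by neither $4$ nor $9$.
\end{ass}

\begin{thm}\label{even}
Let $K$ be a totally real field satisfying Assumption~\ref{ass}. For large $p$, equation \eqref{fermat} has no non-trivial solution with $2\mid abc$.
\end{thm}

The Frey curve has discriminant $16(abc)^{2p}$, and the factor $16$ keeps the primes above $2$ in the level. We use instead a hypergeometric family of rank three which has good reduction at $2$. Most of the work goes into proving that its fibre is automorphic.

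\begin{thm}\label{odd}
Let $K$ be a number field in which $2$ is unramified. Let $f$ be an odd prime such that $2^f-1$ is prime or $2$ is a primitive root modulo $f$. Suppose that one prime above $2$ has residue degree $f$ and the others have residue degree prime to $f$. For large $p$, equation \eqref{fermat} has no non-trivial solution with $2\nmid abc$.
\end{thm}

Every odd prime $f\le19$ is allowed. Together these theorems give our main result.

\begin{thm}\label{main}
The asymptotic Fermat's Last Theorem holds over every totally real field of degree $3$ or $5$. More generally, it holds over every totally real field which satisfies Assumption~\ref{ass} and either has a prime of norm $2$ or satisfies the hypotheses of Theorem~\ref{odd}.
\end{thm}

\begin{remark}
We do not reach all totally real fields, and our bound on $p$ is not effective. Theorem~\ref{even} uses the recent preprint \cite{BLL}. In degree at least $7$, some fields of \cite{DG} fall outside Theorem~\ref{main}; for these, Proposition~\ref{pomey} removes the primitivity and class number hypotheses.
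\end{remark}

Hypergeometric Frey representations, and chains of congruences between them, go back to Darmon \cite{Da} in rank two. The symbols used for Theorem~\ref{odd} are Ross's elements in $K_2$ of the Fermat curve \cite{Ro}.

Sections~\ref{s2} and~\ref{s3} prove Theorems~\ref{even} and~\ref{odd}. Section~\ref{s4} deduces Theorem~\ref{main} and gives examples.

\section{The case $2\mid xyz$}\label{s2}

Let $\omega$ be a primitive cube root of unity. Fix a prime $r\equiv7\pmod{24}$ with $r>30$ and $r>6[K:\QQ]+7$, and fix prime ideals not dividing $6r$ which represent the class group. Scale a non-trivial solution so that $a,b,c$ generate one of these ideals, and put
\[ t=-a^p/c^p,\qquad 1-t=-b^p/c^p. \]

\begin{lemma}\label{frey}
For large $p$, the elements $t$ and $1-t$ are units at all primes above $3r$, and $t$ lies outside any given finite set.
\end{lemma}
\begin{proof}
We argue as in \cite[\S2]{DG}. By \cite{FS}, the $p$-torsion of the Frey curve arises from one of finitely many Hilbert newforms $\mathfrak f$ of level prime to $3r$. If $\mathfrak q\mid3r$ divides $abc$, then a prime above $p$ divides $a_{\mathfrak q}(\mathfrak f)\pm(N\mathfrak q+1)$, which is non-zero by the Ramanujan bound. Next, if the same $t$ occurred for infinitely many $p$, then $t$ and $1-t$ would both be $\pm1$.
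\end{proof}

\subsection{Hypergeometric representations}

Let $F\ni\omega$ be a CM field with maximal real subfield $F^+$, and let $\epsilon$ be the cyclotomic character. For odd $n$, call $\rho:G_F\to\GL_n(\overline\QQ_\ell)$ \emph{polarized} if it is almost everywhere unramified, $\rho^c\cong\rho^\vee$, and it is de Rham with distinct Hodge--Tate weights of sum zero at each embedding. Then $\det\rho$ has finite order. Call $\rho$ \emph{automorphic} if $\rho\otimes\epsilon^{(1-n)/2}$ is attached to a regular algebraic, conjugate self-dual, cuspidal representation of $\GL_n(\mathbb A_F)$.

Automorphic representations satisfy purity and local-global compatibility at all finite places \cite{Ca}. Automorphy is insensitive to a solvable CM base change which preserves irreducibility \cite[Lemma 2.2.2]{BLGGT}. For $n=3$, we call $\rho$ \emph{ordinary} at $v\mid\ell$ if an open subgroup of inertia acts upper triangularly with diagonal $\epsilon^h,1,\epsilon^{-h}$, where $h>0$. \emph{Potentially diagonalizable} is meant as in \cite[\S1.4]{BLGGT}.

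Let $\alpha=(\alpha_1,\alpha_2,\alpha_3)$ have non-zero entries in $\frac1m\ZZ/\ZZ$, and write $[x]=(x,x,x)$. For $z\in U=\PP^1\setminus\{0,1,\infty\}$, consider the surface and the product of Kummer sheaves
\[ X_z:\ x_1x_2x_3=z,\quad x_i\ne1,\qquad \mathcal F=\textstyle\bigotimes_i\mathcal L_{\alpha_i}(1-x_i). \]
The closure of $X_z$ in $(\PP^1)^3$ is smooth with normal crossings boundary, and $\mathcal F$ has non-trivial monodromy along each boundary component. So $H^*_c(X_z,\mathcal F)=H^*(X_z,\mathcal F)$ is concentrated in degree $2$. The spaces $\rho_\alpha(z)=H^2_c(X_z,\mathcal F)(1)$ are the fibres of a compatible system of lisse sheaves $\HH_\alpha$ on $U$ over $\ZZ[\zeta_m,1/m]$. We use the following facts.

\begin{enumerate}
\item[(H1)] $\HH_\alpha$ is tame of rank $3$. Its monodromy is regular unipotent at $0$ and a pseudo-reflection at $1$. At $\infty$ it has eigenvalues $e^{2\pi i\alpha_j}$, with one Jordan block for each distinct eigenvalue \cite[Ch.~8]{Ka}.
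\item[(H2)] Over any field, an irreducible local system on $U$ with a pseudo-reflection at $1$ is determined by its eigenvalues at $0$ and $\infty$, and is given by Levelt's companion matrices \cite[\S3]{BH}. Hence the reduction of $\HH_\alpha$ is irreducible if no $e^{2\pi i\alpha_j}$ reduces to $1$. If $\alpha-\alpha'$ has $\ell$-power order, the Kummer sheaves, and so $\HH_\alpha$ and $\HH_{\alpha'}$, are congruent above $\ell$.
\item[(H3)] Resolving the toric singularities of the Kummer cover shows that $\HH_\alpha(-1)$ is a summand of $R^2$ of a smooth projective family of surfaces $Y\to U$ over $\ZZ[\zeta_m,1/m]$. The regular unipotent monodromy forces the Hodge numbers to be $1,1,1$. By Poincar\'e duality, $\rho_\alpha(z)$ is polarized with weights $-1,0,1$ when $\zeta_m\in F$ and $z\in F^+$.
\item[(H4)] A pure, regular, totally odd, polarizable compatible system is potentially automorphic \cite[Theorem A]{PT}. Hence at each finite place, after a finite extension, the Frobenius-semisimplified Weil--Deligne representation of $\rho_\alpha(z)$ is pure and independent of the coefficient prime. This includes the residue characteristic. We write $N$ for its monodromy operator.
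\end{enumerate}

\begin{lemma}\label{ident}
Up to twist by a character of finite order,
\begin{gather*}
\rho_{[1/3]}(t)\cong\rho_\beta(u),\qquad \beta=(\tfrac16,\tfrac23,\tfrac23),\quad u=-4t/(1-t)^2,\\
\rho_{[1/2]}(z)\cong(\mathrm{Sym}^2H^1(E_z))(1),\qquad E_z:Y^2=X^3+2X^2+\tfrac z{z-1}X.
\end{gather*}
\end{lemma}
\begin{proof}
These are forms of the identities of Whipple and Clausen. The pullback $u^*\HH_\beta$ is irreducible, as its rank is odd. It is regular unipotent at $t=0,\infty$, unramified at $t=-1$, and $e^{2\pi i/3}$ times a transvection at $t=1$. The symmetric square is regular unipotent at $0,\infty$ and minus a reflection at $1$. After a Kummer twist, (H2) identifies the sheaves geometrically. They then differ by a constant character with Hodge--Tate weights $0$.
\end{proof}

\begin{lemma}\label{local}
Fix $\alpha$ and a finite extension $L/\QQ_\ell$. Let $z\in F^+$, and let $v\mid\ell$ be a place with $F_v\subset L$. Consider an $\ell$-adic member of $\rho_\alpha(z)$ at $v$.
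\begin{enumerate}
\item It is ordinary if $z$ is close enough to $0$. If $\ell\nmid m$, it suffices that $v(z)>0$, or that $v(z)<0$ and $\alpha=[x]$.
\item It is potentially diagonalizable if the $\alpha_i$ are distinct and $z$ is close enough to $\infty$.
\item It is ordinary if $\ell=2$, $z/4$ is a unit and $\alpha-(\frac12,0,0)$ has odd order.
\item Let $\ell$ be odd, and let $\alpha-(d_1,d_2,d_3)/\ell$ have order prime to $\ell$, with $d_i\in\FF_\ell^\times$. It is potentially crystalline if $z$ is a unit and $T^3-\bar z\prod(T+d_i)$ has two simple roots.
\end{enumerate}
\end{lemma}
\begin{proof}
By (H4), we may compute $N$ and the Frobenius eigenvalues $\ell'$-adically, with $\ell'\ne\ell$. If the slopes are $-1,0,1$, the Newton and Hodge polygons agree and the representation is ordinary. This holds when $N^2\ne0$.

(1) Pass to the cover of $U$ trivializing $\HH_\alpha$ modulo $\ell'$. Take a small punctured disc above $0$, with parameter $s$ such that $z=s^e$. The monodromy on it is pro-$\ell'$, hence of Kummer type. So $N=N_1+v(s)N_0$ with $N_0$ regular nilpotent, and $N^2\ne0$ for large $v(s)$. The assertion for $\ell\nmid m$ follows from tameness.

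(2) Do the same at $\infty$, with $z=s^{-e}$. The sheaf now extends over $s=0$, and the central fibre is a sum of characters, namely the eigenlines of the monodromy. The $\ell'$-adic sheaf is constant on the disc, so $N=0$. The $\ell$-adic fibres are thus potentially crystalline. Their inertial types have bounded order, because the coefficient field is fixed, so they are all crystalline over one finite extension. They converge to the central fibre as $s\to0$. The crystalline lifting space has finitely many components, each closed. For small $s$ the fibre therefore lies on a component containing the central fibre.

For the last two parts, let $\mathcal X$ be a smooth model of $X_z$ on which $\mathcal F$ is lisse, with special fibre $\mathcal X_0$. The map $H^2_c(\mathcal X_0,\mathcal F)\to H^2_c(X_z,\mathcal F)$ is Galois equivariant and respects the cup product with $H^2_c(\,\cdot\,,\mathcal F^\vee)$. It is therefore injective if $H^2_c(\mathcal X_0,\mathcal F)=H^2(\mathcal X_0,\mathcal F)$.

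(3) Put $x_1=4y$. The cover $\sqrt{1-4y}$ reduces to $w^2+w=y$. The special fibre gives a hypergeometric sheaf of type $(3,2)$, which has rank $3$ and satisfies $H^2_c=H^2$ \cite[Theorem 8.4.2]{Ka}. So the map is bijective. The trace of Frobenius is
\[ \sum_{x_2,x_3\ne0,1}\pm\chi_2(1-x_2)\chi_3(1-x_3)\equiv1\pmod2, \]
where $\chi_2,\chi_3$ are non-trivial characters. After the Tate twist one slope is $-1$. The same holds for the dual, so the slopes are $-1,0,1$.

(4) Put $g=\prod(1-x_i)^{d_i}$. Its critical points on the special fibre are $x_i=T/(T+d_i)$, with $T$ a root of the given polynomial. Simple roots give non-degenerate points. Near the lift of such a point, after extending $L$, there are coordinates with $g=g_0(1+z_1z_2)$ and $g_0$ an $\ell$-th power. Put $z_i=(\zeta_\ell-1)^{\ell/2}Z_i$. The $\ell$-th root of $g$ then reduces to an Artin--Schreier cover with function $Z_1Z_2$, up to a scalar. We obtain a model whose special fibre consists of two affine planes, each with $H^2_c=H^2$ of dimension one and weight two. So $\rho_\alpha(z)$ has two Frobenius eigenvalues of weight zero, and purity gives $N=0$.
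\end{proof}

\subsection{Irreducibility}

Let $E$ be the curve $Y^2=X^3-X$. The map
\[ \phi:E\to\PP^1,\qquad Q\mapsto X(3Q)^2 \]
is Galois over $k_0=\QQ(i,E[3])$, with group $\Lambda=E[3]\rtimes\mu_4$. It is branched at $0,1,\infty$ with indices $4,2,4$.

\begin{lemma}\label{mod2}
Over $k_0$, the projective reductions of $\HH_{[1/3]}$ and $\HH_{[2/3]}$ modulo $2$ have monodromy group $\Lambda$ and cut out the cover $\phi$. The preimage of $E[3]$ in $\GL_3$ acts absolutely irreducibly.
\end{lemma}
\begin{proof}
Embed $\Lambda$ in $\mathrm{PSU}_3(2)=(\ZZ/3)^2\rtimes Q_8\subset\PGL_3(\FF_4)$. The preimage of $E[3]$ is a Heisenberg group, and it acts irreducibly. The three local monodromies lift to a regular unipotent element, a transvection and a regular unipotent element. Their product is a cube root of unity, which is not $1$ by irreducibility. By (H2) this local system is one of the two reductions, and the other is its conjugate over $\FF_2$. This proves the geometric statement. The arithmetic one follows because $\Lambda$ has trivial centralizer in $\PGL_3$.
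\end{proof}

\begin{lemma}\label{wild}
Let $v\mid3$ be as in Assumption~\ref{ass}. After possibly exchanging $a$ and $b$, the wild inertia group at $v$ has projective image $E[3]$ in $\rho_{[1/3]}(t)$ modulo $2$.
\end{lemma}
\begin{proof}
Let $\phi(Q)=t$. By Lemma~\ref{frey}, $3Q$ is defined over an unramified extension of $K_v$. As $E$ is supersingular at $3$, inertia acts on $E[3]$ through the $e$-th powers in $\FF_9^\times$, where $e=e(v|3)$. This action is irreducible because $4\nmid e$. The wild inertia moves $Q$ by an inertia-stable subgroup of $E[3]$, so by all of $E[3]$ or trivially.

Suppose the second alternative holds for both $t$ and $1-t$. The triplication formula gives $s,s'$ in a tame extension of $K_v$ with $\phi_0(s)+\phi_0(s')=1$, where
\[ \phi_0(s)=s\Bigl(\frac{s^2+6s-3}{3s^2-6s-1}\Bigr)^4. \]
Let $\mathfrak m$ be the maximal ideal. Since $\phi_0$ reduces to $s^9$, both $s,s'$ are units and $\varepsilon=s+s'-1\in\mathfrak m$. Modulo $9$ we have
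\[ \phi_0(s)\equiv s^9+3g(s),\quad g(s)=s^7(s+1)(s-1)^3,\qquad (s+s')^9\equiv s^9+s'^9+3s^3s'^3(s^3+s'^3). \]
Hence, modulo $3\mathfrak m$,
\[ \varepsilon^9\equiv3\bigl(s^3s'^3-g(s)-g(s')\bigr)\equiv3s^3s'^3\bigl(1+(s+1)(s^3+s-1)\bigr)\equiv3s^5s'^5. \]
So $9v(\varepsilon)=v(3)$, which is impossible in a tame extension when $9\nmid e$.
\end{proof}

We fix this ordering of $a$ and $b$ from now on.

\subsection{Automorphy lifting}

We use the following theorem of Bartlett, Le Hung and Levin, stated in our normalization.

\begin{thm}[{\cite[Theorems 1.1 and 1.2]{BLL}}]\label{bll}
Let $\ell\ge5$.
\begin{enumerate}
\item A three-dimensional potentially crystalline representation of an $\ell$-adic field with weights $-1,0,1$ is potentially diagonalizable.
\item Suppose that the places of $F^+$ above $\ell$ split in $F$. Let $\rho$ be polarized of dimension $3$ and potentially crystalline with weights $-1,0,1$. If $\bar\rho(G_{F(\zeta_\ell)})$ is irreducible and adequate and $\bar\rho$ has an automorphic lift, then $\rho$ is automorphic.
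\end{enumerate}
\end{thm}

We also need lifting theorems when $\ell=2,3$ or $\zeta_\ell\in F$. They are variants of those in \cite{Ge,BLGGT}. For $\ell=2$ compare \cite{Th3} and \cite[\S5]{BCGP}; our group $\Lambda$ is not adequate, but fixing the determinant removes the difficulty.

Suppose that $\ell\nmid n$ or $\ell=n=3$, and put $\hat G=\mathrm{SL}_n$ or $\GL_3$ respectively. Its Lie algebra $\gg$ over $k=\overline\FF_\ell$ is self-dual for the trace form. Call $\bar\rho$ \emph{big} if the projective image of $G_{F(\zeta_{\ell^\infty})}$ contains a subgroup $S$, stable under conjugation by $G_{F^+}$, such that:
\begin{itemize}
\item $H^1(S,\gg)=0$;
\item the algebras $k[h]$, for regular semisimple $h$ lifting elements of $S$, span $M_n(k)$;
\item if $\ell=3$, then $S$ has index prime to $3$ in the projective image of $G_F$.
\end{itemize}
For $n=3$, this holds if the projective image has one of the following characteristic subgroups $S$:
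\begin{itemize}
\item $E[3]$, for $\ell=2$. Its order is odd and its non-trivial elements are regular semisimple.
\item $\PSL_3(q)$, for a power $q\ge13$ of $\ell\ne3$. Here $\gg$ is irreducible and $H^1=0$ by \cite{CPS}.
\item $\PSL_2(13)$ or $\PSL_2(27)$, for $\ell=13$ or $3$, acting by $\mathrm{Sym}^2$. These are adequate \cite[Corollary 9.4]{GHT}, and each semisimple element is a power of a regular one.
\end{itemize}

In the next statement, semistable at $v\nmid\ell$ means unipotently ramified.

\begin{prop}\label{patch}
Let $\rho'$ be automorphic with big reduction. Let $\Sigma$ be a finite set of finite places of $F^+$, split in $F$, containing those above $\ell$ and those where $\rho'$ ramifies. Suppose that $\rho'$ is semistable and residually trivial at $\Sigma$. Consider the conjugate self-dual deformations of $\bar\rho'$ which are unramified outside $\Sigma$, semistable at $\Sigma$, and of determinant $\det\rho'$ if $\ell\nmid n$. Let $R$ classify either
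\begin{enumerate}
\item[(a)] those lying on the same local components as $\rho'$; or
\item[(b)] those that are ordinary with the weights of $\rho'$, when $n=3$ and $\rho'$ is ordinary.
\end{enumerate}
Then $R$ is finite over $\ZZ_\ell$ and its $\overline\QQ_\ell$-points are automorphic. Moreover, if $\ell\nmid n$, any choice of local components with regular weights defines a global ring of dimension at least one.
\end{prop}
\begin{proof}
Finiteness and automorphy can be checked after a solvable base change preserving bigness, as in \cite[Lemmas 1.2.3 and 2.2.2]{BLGGT}. For these we may assume that $F/F^+$ is unramified at finite places, that $Nv\equiv1\pmod{\ell^2}$ for $v\in\Sigma$ prime to $\ell$, and that the local degrees above $\ell$ are large. Extend representations to $G_{F^+}\to\GL_n\rtimes\{1,j\}$ as in \cite[\S2]{CHT}, and deform by $\hat G$. We have $H^0(F^+,\gg)=0$. We frame at $\Sigma$ and also at the real places.

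\emph{Taylor--Wiles primes.} Let $L_i$ be the splitting field of $\operatorname{ad}\bar\rho'$ over $F(\zeta_{\ell^i})$. Inflation-restriction gives
\[ H^1(\Gal(L_i/F^+),\gg(1))=H^1(\Gal(L_i/F^+)/S,\gg(1)^S). \]
This vanishes if $\ell\nmid n$. If $\ell=3$, then $F=F^+(\omega)$, the module $\gg(1)^S$ is the trivial line, and the group has cyclic Sylow $3$-subgroups. In both cases the dimension is at most $h^0(F^+,\gg(1))$.

Let $\xi$ be a class outside this subspace. Its values on $G_{L_i}$ span a non-zero submodule of $\gg$. This submodule is not orthogonal to some $k[h]$, so it is not contained in $(h-1)\gg$. By Chebotarev there is a split place $v$, with $Nv\equiv1\pmod{\ell^i}$ and regular semisimple Frobenius, at which $\xi$ is non-zero. So there are sets $Q$ of such places, of size independent of $i$, whose dual Selmer group has dimension $h^1_Q\le h^0(F^+,\gg(1))$. By the Greenberg--Wiles formula, the framed ring at level $Q$ is generated over the completed tensor product $R^{\rm loc}$ of the local rings by
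\begin{equation}\label{gens}
h^1_Q-h^0(F^+,\gg(1))+|Q|\operatorname{rk}\hat G\ \le\ |Q|\operatorname{rk}\hat G
\end{equation}
elements.

\emph{Dimensions.} Since $n$ is odd, the lifts at a real place are the symmetric matrices, with fixed determinant if $\ell\nmid n$. This space is smooth of relative dimension $\dim\hat G-n(n-1)/2$, also for $\ell=2$. The deficit cancels the contribution of the regular weights above $\ell$. So in fixed weight the relative dimension of $R^{\rm loc}$ equals the number of framing variables. For $Q=\emptyset$, Poitou--Tate duality bounds the number of relations by $h^1_\emptyset$. Together with the equality on the left of \eqref{gens}, this proves the last assertion.

\emph{Patching.} Use algebraic modular forms on a definite unitary group which is quasi-split at all finite places, with fixed central character if $\ell\nmid n$. Take Iwahori level at $\Sigma$. To make the level neat, impose principal congruence level at one further Taylor--Wiles place $v_1$ of large residue characteristic, and frame there too. All lifts at $v_1$ are sums of tame characters, and all components at $v_1$ have the same special fibre.

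In case (a), use the weight of $\rho'$. In case (b), use Hida families as in \cite{Ge}, over the component of weight space containing $\rho'$, together with the ordinary lifting rings. The latter are irreducible of the expected dimension, by the argument of \cite[Proposition 3.14]{Th2}. Indeed, the generic fibre of the space of lifts with a flag is a connected local complete intersection. For large local degree it is regular in codimension one, and none of this requires $\ell$ to be odd.

Patching gives a module $M_\infty$ over $R_\infty=R^{\rm loc}[[x_1,\dots,x_{|Q|\operatorname{rk}\hat G}]]$ of depth $\dim R_\infty$. Its support is thus a union of components. An automorphic point is generic at every place, so it lies on only one component. This proves (a).

For (b) we use Taylor's argument \cite{Ta}. At each $v\in\Sigma$ prime to $\ell$, replace the trivial tame characters by $1,\chi,\chi^{-1}$, with $\chi$ of order $\ell^2$. This changes neither the local ring nor $M_\infty$ modulo the uniformizer. The new local ring is irreducible, and each generic point of the special fibre of the unipotent ring lies on a single component. These facts are \cite[Proposition 3.1]{Ta}. Its proof applies to $\ell\le3$ as well, since $\sigma^{Nv}=\sigma$ for unipotent $\sigma$ in characteristic $\ell$.

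It follows that the support of $M_\infty$ contains the whole special fibre, so $R$ is finite. It also follows that every choice of components at $\Sigma$ occurs in the support, for some component at $v_1$. Given a point $\rho$ of $R$, we thus get an ordinary automorphic $\rho''$ on the same components at $\Sigma$, with finite inertia at $v_1$. Make $\rho''$ unramified at $v_1$ by a solvable base change, and patch again with a new auxiliary place. Now $\rho$ lies on the unique component through $\rho''$, so it is automorphic.
\end{proof}

\begin{thm}\label{lift}
Let $\rho,\rho'$ be polarized of dimension $3$, with weights $-1,0,1$ and the same big reduction. Suppose that $\rho'$ is automorphic. Then so is $\rho$, in each of the following cases:
\begin{enumerate}
\item both are ordinary above $\ell$;
\item $S=\PSL_3(q)$, and at each place above $\ell$ both are ordinary or both are potentially diagonalizable;
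\item $S=\PSL_3(q)$, $\ell\ge5$, and $\rho$ is potentially crystalline.
\end{enumerate}
\end{thm}
\begin{proof}
If $\ell\ne3$, twist $\rho'$ by the cube root of the $\ell$-power order character $\det\rho/\det\rho'$. After a solvable base change, both representations satisfy the conditions on $\Sigma$ in Proposition~\ref{patch}. Then (1) is case (b).

For (2) we use the lifting method of Khare and Wintenberger and the tensor product trick of Harris, as in \cite[\S4.1]{BLGGT}. Let $\Sigma_0$ be the set of places above $\ell$ where the two representations are not both ordinary. We may assume that at $v\in\Sigma_0$ the representation $\rho$ is on the crystalline component of a sum of characters $\Psi_v$, and likewise for $\rho'$. We may also assume that $D=\epsilon^3\oplus1\oplus\epsilon^{-3}$ is residually trivial, and $\det\rho$ trivial, at all places above $\ell$. Let $R_\rho$ be the global ring defined by the crystalline component of $D$ at $\Sigma_0$ and by components through $\rho$ elsewhere, chosen ordinary above $\ell$. It has dimension at least one and its points are ordinary.

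Choose a cyclic cubic CM extension $M/F$, split at $\Sigma$ and disjoint from the fields $L_i$. Choose conjugate self-dual algebraic characters $\theta,\theta'$ of $G_M$ as follows. The representation $\Ind\theta$ has the weights of $D$. The representation $\Ind\theta'$ has the weights of $\Psi_v$, character by character, at $v\in\Sigma_0$, and those of $D$ elsewhere. Both characters have the same reduction, of large prime order, which is ramified at exactly one of the three places above some split prime of $F$. Such characters come from the anisotropic torus $U(1)$.

The projective image $S'$ of $\Ind\bar\theta$ has order prime to $\ell$, and the algebras $k[h']$ of its regular semisimple elements span $M_3(k)$. Hence $\bar\rho\otimes\Ind\bar\theta$ is big, with subgroup $S\times S'$: use the elements $h\otimes h'$, where no ratio of two eigenvalues of $h$ is a cube root of unity.

After a further solvable base change, $\rho_1\otimes\Ind\theta'$ and $\rho\otimes\Ind\theta$ lie on common local components for every point $\rho_1$ of $R_\rho$. At $\Sigma_0$ this is the component of $D\otimes\Psi_v$. We apply Proposition~\ref{patch}(a) with $n=9$, matching determinants by a finite twist. Automorphy of $\rho$ is equivalent to that of $\rho\otimes\Ind\theta$, by automorphic induction and \cite[Lemma 2.2.4]{BLGGT}. So $\rho$ is automorphic if and only if $\rho_1$ is. If $\rho$ is automorphic, then $R_\rho$ is also finite, since it is finite over the ring in dimension $9$.

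Applied to $\rho'$, this produces an ordinary automorphic point of $R_{\rho'}$. By case (b), $R_\rho$ is then finite and its points are automorphic. Having dimension at least one, it has a point $\rho_1$. Hence $\rho$ is automorphic.

For (3), note that an affine generic character of the pro-$\ell$ Iwahori subgroup is residually trivial. Representations containing it are supercuspidal \cite[\S9]{GR}. Working on the definite unitary group with neat level, we may therefore replace $\rho'$ by a congruent automorphic representation of the same weights which is potentially crystalline. Now apply Theorem~\ref{bll}(1) and case (2).
\end{proof}

\subsection{Modularity}

\begin{prop}\label{modular}
For large $p$, the system $\rho_{[1/3]}(t)$ is automorphic over $K(\omega)$.
\end{prop}
\begin{proof}
Let $u,\beta$ be as in Lemma~\ref{ident}, and put $\delta'=(0,\frac1{13},-\frac1{13})$. For suitable $z$ and $\delta$, we carry automorphy along the following congruences, each modulo the prime shown:
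\begin{multline*}
\rho_{[1/2]}(z)\xrightarrow{13}\rho_{[1/2]+\delta'}(z)\xrightarrow{3}\rho_{[1/6]+\delta'}(z)\xrightarrow{13}\rho_{[1/6]}(z)\\
\xrightarrow{2}\rho_{[2/3]}(u)\xrightarrow{r}\rho_{[2/3]+\delta}(u)\xrightarrow{2}\rho_{\beta+\delta}(u)\xrightarrow{r}\rho_\beta(u).
\end{multline*}
At each place above $2$, either $u/4$ is a unit or $u$ is very close to $0$ or $\infty$, because $t$ and $1-t$ are $p$-th powers. We use the classification of the subgroups of $\PSL_2(q)$ and $\PSL_3(q)$ due to Dickson, Mitchell and Hartley \cite{Kin}.

\emph{Step 1: the choice of $z$.} Put $d=u(u-1)^2$. The curve $A:Y^2=X^3-dX$ has the points $T=(0,0)$ and $P=(u(u-1),d)$. The map
\[ \psi:A\to\PP^1,\qquad \psi(Q)=X(P+3Q)^2/d \]
is a form of $\phi$ over $K$, with $\psi(O)=u$. By Lemma~\ref{mod2}, the pullback under $\psi$ of the projective reduction of $\HH_{[2/3]}$ modulo $2$ is constant. So for $z=\psi(Q)$, the reductions of $\rho_{[1/6]}(z)$ and $\rho_{[2/3]}(u)$ differ by a character $\theta$. The character $\theta\theta^c$ is a self-twist of order dividing $3$. Replacing $\theta$ by $\theta^2\theta^c$, we get $\theta\theta^c=1$. We absorb its Teichm\"uller lift into $\rho_{[1/6]}(z)$ in the fourth link.

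By Lemmas~\ref{ident} and~\ref{wild}, the projective image of $\rho_{[2/3]}(u)$ modulo $2$ over $K(\zeta_{39})$ contains $E[3]$. Let $L$ be the field cut out by this reduction. Choose a solvable totally real $K_1/K$, disjoint from $L$, such that $T-P=3Q_v$ with $Q_v\in A(K_{1,v})$ for every $v\mid78$. The effective divisors of degree three on $A$ with sum $T-P$ form a projective plane over $K_1$. By weak approximation, choose one which splits into distinct rational points
\begin{itemize}
\item at every real place;
\item at finitely many places whose Frobenius elements meet all classes of $\Gal(LK_1/K_1)$;
\item at every $v\mid78$, the points being very close to $Q_v$ but different from it.
\end{itemize}
Its splitting field $K'$ is totally real, solvable over $K_1$ and disjoint from $L$. If $Q$ is one of its points, then $P'=P+3Q$ is very close to $T$ at all places above $78$ and is not equal to $T$. So $P'$ has infinite order. Adding sufficiently divisible multiples of $P'$ to $Q$, we get infinitely many $z=\psi(Q)\in K'$ that are very close to $0$ at all places above $78$.

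Modulo $13$, the geometric projective monodromy groups of $\HH_{[1/2]}$ and $\HH_{[1/6]}$ are irreducible subgroups of $\PGL_3(13)$ of order divisible by $13$. Their socle $S$ is therefore $\PSL_2(13)$ or $\PSL_3(13)$. Modulo $3$, the sheaf $\HH_{[1/2]+\delta'}$ is self-dual by (H2). Its group is an irreducible subgroup of $\PGL_2(27)$ of order divisible by $39$, so it contains $S=\PSL_2(27)$.

Since $\Lambda$ is solvable, these groups still contain $S$ after pullback to $A$. The cover of $A$ attached to a subgroup not containing $S$ is not abelian, so it has genus at least two. By Faltings' theorem, the projective images over $F'=K'(\zeta_{39})$ contain $S$ for all but finitely many of our $z$. Also, $E_z$ is modular for all but finitely many $z\in K'$ \cite[Theorem 5]{FLS}. Fix a $z$ with all these properties.

\emph{Step 2: the first four links.} The curve $E_z$ has non-integral $j$-invariant, so it has no complex multiplication. By Lemma~\ref{ident} and the Gelbart--Jacquet lift, $\rho_{[1/2]}(z)$ is automorphic over $F'$. By Lemma~\ref{local}(1), both sides of each of the first four links are ordinary at the linking prime. For $\rho_{[2/3]}(u)$ this uses that $v(u)\ne0$ for all $v\mid2$. Theorem~\ref{lift}(1) and descent show that $\rho_{[2/3]}(u)$ is automorphic over $K(\omega)$.

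\emph{Step 3: the choice of $\delta$.} By Lemma~\ref{frey}, $u$ is a unit above $r$. Choose $\delta=(d_1,d_2,d_3)/r$, with the $d_i\in\FF_r^\times$ distinct and of non-zero sum, such that $X^3-\bar u\prod(X+d_i)$ is separable at every place of $K$ above $r$. Each discriminant has degree at most $6$ in the $d_i$ and is non-zero at $(1,1,1)$. So such a choice exists, because $r>6[K:\QQ]+7$. There are only finitely many possible $\delta$, so Lemma~\ref{local} applies uniformly for large $p$.

Modulo $r$, the geometric projective monodromy groups of $\HH_{[1/3]}$ and $\HH_{[2/3]}$ are irreducible, generated by unipotent elements, and contain a transvection. So they equal $\PSL_3(r)$. Modulo $2$, the group of $\HH_{[2/3]+\delta}$ is irreducible and generated by an element of order $4$ and a pseudo-reflection of order $r$. As $r\equiv7\pmod8$, it divides no $2^j+1$, which excludes the unitary groups. So this group is $\PSL_3(q)$ for a power $q>r$ of $2$.

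A non-trivial element of $\PSL_3(q)$ fixes a proportion at most $4/(3q)$ of the cosets of any proper subgroup \cite[Theorem 1]{LS}. In our cases $q\ge31$, and the branching indices $e_i$ are $(r,r,r)$ or $(4,r,r)$. Thus
\[ \Bigl(1-\frac4{3q}\Bigr)\sum_i\Bigl(1-\frac1{e_i}\Bigr)>2, \]
and by Riemann--Hurwitz every proper subgroup gives a curve of genus at least two. By Faltings' theorem and Lemma~\ref{frey}, for large $p$ the projective images over $K(\zeta_{3r})$ in the last three links contain $\PSL_3(q)$.

\emph{Step 4: the last three links.} Work over $K(\zeta_{3r})$. The first is given by Lemma~\ref{local}(4) and Theorem~\ref{lift}(3). In the second, Lemma~\ref{local}(1)--(3) shows that both sides are potentially diagonalizable where $u$ is close to $\infty$, and ordinary at the other places above $2$. So Theorem~\ref{lift}(2) applies. Finally, $\rho_\beta(u)$ is a finite twist of $\rho_{[1/3]}(t)$, which is crystalline above $r$ by Lemma~\ref{frey} and (H3). So Theorem~\ref{lift}(3) applies once more.
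\end{proof}

\subsection{Level lowering}

Let $F=K(\omega)$. Let $\Sigma$ consist of the primes above $3$ and the fixed ideal class representatives. Let $\rho$ be a $p$-adic member of $\rho_{[1/3]}(t)\otimes\chi$. Here $\chi$ is the cubic Kummer character of $c^{\pm p}$, with the sign chosen to cancel the scalar monodromy at $\infty$. Then $\rho$ is polarized and automorphic.

\begin{lemma}\label{flat}
For large $p$, the representation $\bar\rho$ is unramified outside $\Sigma$ and $p$. Above $p$ it is Fontaine--Laffaille with weights $-1,0,1$.
\end{lemma}
\begin{proof}
By (H3), we need only consider primes outside $\Sigma$ at which $t$ reduces to $0$, $1$ or $\infty$. Up to an unramified twist, $\rho$ is then a fibre of a sheaf $\mathcal V$ with unipotent monodromy at that cusp. The local parameter $s=t$, $1-t$ or $1/t$ takes a value $y_0^p$. Away from $p$, inertia thus acts by $p$-th powers of a unipotent matrix, hence trivially on $\bar\rho$.

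Now consider a prime above $p$. By semistable reduction in characteristic zero, the family $Y$ becomes semistable near $\sigma=0$ after a base change $s=\sigma^e$, where we take $3\mid e$. This model spreads out to all large $p$. We may make an unramified extension to adjoin $\mu_e$. By Faltings' comparison theorem \cite[Theorem 6.2]{Fa}, the sheaf $R^2\FF_p$ is associated with a logarithmic Fontaine module with filtration in degrees $0,1,2$. His functor from Fontaine modules to local systems is fully faithful, with image stable under subquotients \cite[Theorem 2.6]{Fa}.

Pull back by $\sigma=\tau^p$. This map commutes with the standard Frobenius lifts, and it kills the pole of the connection modulo $p$. So the subquotient $\overline{\mathcal V}(-1)$ is associated with a Fontaine module without pole at $\tau=0$. This local system is pulled back from one that is lisse at $y=0$, where $y=\tau^e$. By full faithfulness, the module is $\mu_e$-equivariant with trivial action on its fibre at $0$. As $p\nmid e$, it descends to the $y$-line. Specializing at $y_0$ proves the claim, the weights being constant on the base.
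\end{proof}

\begin{proof}[Proof of Theorem~\ref{even}]
Suppose that $t$ reduces to a cusp at a prime $\mathfrak P\mid2$ of $F$, of norm $q$. By (H1), $\rho$ has $N\ne0$ at $\mathfrak P$. So two eigenvalues of $\bar\rho(\mathrm{Frob}_{\mathfrak P})$ have ratio $q$.

By Lemmas~\ref{mod2} and~\ref{wild} and local-global compatibility, a wild inertia group above $3$ acts irreducibly on $\rho$ through a finite $3$-group. Hence $\bar\rho|_{G_{F(\zeta_p)}}$ is irreducible, and so it is adequate for $p\ge11$ \cite[Proposition 2.1.2]{BLGGT}.

Bellovin and Gee \cite[\S5.1]{BG} prove the following for $p\ge2(n+1)$ and $\zeta_p\notin F$. An odd polarized $\bar\rho$ which is irreducible on $G_{F(\zeta_p)}$ has a lift on any prescribed polarized local components, provided those above $p$ are regular and potentially diagonalizable. No new ramification is introduced, and the places need not split in $F$.

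At $\Sigma$ we take components through $\rho$. Above $p$ we take crystalline components with weights $-1,0,1$. These exist by Lemma~\ref{flat}, since the Fontaine--Laffaille lifting problem is formally smooth; see \cite[\S2.4.1]{CHT} for split places and \cite[\S3.2]{LTXZZ} for inert ones. The resulting lift is automorphic over $F$, by Theorem~\ref{bll}(2) and solvable base change. Let $\pi$ be the corresponding cuspidal representation.

The $2$-adic member of our system is defined over $\ZZ_2[\omega]$. It is therefore trivial modulo $4$ over an extension of bounded degree. At each place of $\Sigma$ there are finitely many such extensions, and inertia acts unipotently over them. So $\pi$ has bounded conductor supported on $\Sigma$, and fixed infinitesimal character. It therefore belongs to a finite set independent of $p$.

Each such $\pi$ is unramified at $\mathfrak P$. Its Frobenius eigenvalues $\gamma_1,\gamma_2,\gamma_3$ there are algebraic and have equal absolute values. So $\prod_{i\ne j}(\gamma_i-q\gamma_j)$ is a non-zero algebraic number from a finite list. It is divisible by a prime above $p$, which bounds $p$.
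\end{proof}

\section{The case $2\nmid xyz$}\label{s3}

Assume the hypotheses of Theorem~\ref{odd}. Write a solution as $x^p+y^p=1$, where $x$ and $y$ are units above $2$.

\subsection{A reciprocity law}

Let $W$ be the ring of Witt vectors of $\overline\FF_2$, with Frobenius $\varphi$. For $w\in W^\times$, define $\partial w\in\overline\FF_2$ by $\varphi(w)/w^2\equiv1+2\,\partial w\pmod4$. In an unramified extension of $\QQ_2$, the Hilbert symbol of two units is $(-1)^{\Tr(\partial w\,\partial w')}$. This is the classical formula $(1+2a,1+2b)=(-1)^{\Tr ab}$.

For each embedding $\sigma:K\to W[1/2]$, let $x_\sigma,y_\sigma\in\overline\FF_2$ be the residues of $x,y$. Put $\xi_\sigma=\partial\sigma x$ and $\eta_\sigma=\partial\sigma y$, and put $\lambda_\sigma=x_\sigma^p$ and $\mu_\sigma=y_\sigma^p$. Applying $\varphi$ to the equation gives
\begin{equation}\label{rel}
\lambda_\sigma^2\xi_\sigma+\mu_\sigma^2\eta_\sigma=\lambda_\sigma\mu_\sigma.
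\end{equation}
Define
\[ G_\xi(Z)=\frac Z{1+Z}+\xi\frac{Z^2}{1+Z^2},\qquad R(Z_1,Z_2)=\sum_\sigma G_{\xi_\sigma}(x_\sigma Z_1)\,G_{\eta_\sigma}(y_\sigma Z_2). \]

\begin{lemma}\label{recip}
For all integers $m,n$ we have $\sum_{\zeta^p=1}R(\zeta^m,\zeta^n)=R(1,1)$.
\end{lemma}
\begin{proof}
Consider the Hilbert symbol $(1-\zeta^mx,1-\zeta^ny)$ over the totally complex algebra $K\otimes\QQ(\zeta)$, where $\zeta=\zeta_p$. Let $v$ be an odd place. If $v(1-\zeta^mx)>0$, then $v(y)>0$ and the second entry is a square; the same holds with the entries exchanged. If $v(x)<0$, then $(-y/x)^p\equiv1$ and the symbol equals $(-x,x)=1$. Otherwise both entries are units. So the product of the symbols above $2$ is $1$. Expanding $\varphi(1-\zeta\,\sigma x)$ modulo $4$ gives $\partial(1-\zeta\,\sigma x)=G_{\xi_\sigma}(x_\sigma\zeta)$, and the lemma follows.
\end{proof}

\subsection{Comparing two exponents}

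\begin{proof}[Proof of Theorem~\ref{odd}]
Let $N$ be the least common multiple of the orders of the multiplicative groups of the residue fields above $2$. Then $N=(2^f-1)N'$ with coprime factors. Represent each primitive pair modulo $N$ by coprime odd positive integers $(m,n_0)$, and let $M=4N\prod mn_0$.

Suppose that infinitely many exponents occur. Then two solutions, with exponents $p'>p>M$ congruent modulo $M$, have the same data $(x_\sigma,y_\sigma,\xi_\sigma,\eta_\sigma)_\sigma$. Let $\Delta=p'-p$, and let $2Q\ge4$ be the exact power of $2$ dividing $\Delta$. For one of our pairs put $n=Qn_0$, and consider
\[ \Omega=R(z^m,z^n)\Bigl(\frac1{z^p+1}+\frac1{z^{p'}+1}\Bigr)\frac{dz}z
=R(z^m,z^n)\frac{z^p(z^\Delta+1)}{(z^p+1)(z^{p'}+1)}\frac{dz}z. \]
This differential is regular at $0$ and $\infty$. By Lemma~\ref{recip} for $p$ and for $p'$, its residues at the $p$-th and $p'$-th roots of unity sum to zero. So the remaining residues sum to zero as well.

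In the term indexed by $\sigma$, the two factors of $R$ have poles of order at most $2$ and $2Q$. These poles are roots of unity of order dividing $Nmn_0$, where $z^\Delta+1$ vanishes to order $2Q$. So a pole survives only at a point $z_0$ with $x_\sigma z_0^m=y_\sigma z_0^n=1$. Write $z=z_0(1+\tau)$, $w=z_0^{-p}$ and $h(w)=w/(1+w)^2$. Then
\begin{gather*}
G_{\xi_\sigma}(x_\sigma z^m)=\xi_\sigma\tau^{-2}+\tau^{-1}+O(1),\qquad
G_{\eta_\sigma}(y_\sigma z^n)(z^\Delta+1)=\eta_\sigma+O(\tau^2),\\
\frac{z^{p-1}\,dz}{(z^p+1)(z^{p'}+1)}=\bigl(h(w)+O(\tau^2)\bigr)d\tau.
\end{gather*}
The residue is $\eta_\sigma h(w)$. Hence, for every primitive pair $(m,n)$ modulo $N$,
\begin{equation}\label{res}
\sum\eta_\sigma h(w)=0,
\end{equation}
the sum being over the pairs $(\sigma,w)$ with $w^N=1$ and $(w^m,w^n)=(\lambda_\sigma,\mu_\sigma)$.

Fix $\sigma$ above the prime of degree $f$, and drop the subscript. Let $w$ be any generator of $\langle\lambda,\mu\rangle\subset\FF_{2^f}^\times$. Choose $(m,n)$ with $(w^m,w^n)=(\lambda,\mu)$ and $m\equiv n\equiv1\pmod{N'}$. The other primes above $2$ do not contribute to \eqref{res}, since $\lambda_\sigma\ne\mu_\sigma$ always. So $\Tr(\eta h(w))=0$, the trace being from $\FF_{2^f}$ to $\FF_2$. By symmetry, $\Tr(\xi h(w))=0$.

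We have $h(w)=j+j^2$ with $j=1/(1+w)$. So the $h(w)$ span a non-zero Frobenius-stable subspace of the trace zero hyperplane. If $2$ is a primitive root modulo $f$, this hyperplane is irreducible. If $2^f-1$ is prime, then $w$ runs through $\FF_{2^f}\setminus\FF_2$. In both cases the $h(w)$ span the hyperplane, so $\xi,\eta\in\FF_2$.

Since $\mu=1+\lambda$, relation \eqref{rel} is now a non-zero equation of degree at most two for $\lambda$ over $\FF_2$. This is impossible, because $\lambda\in\FF_{2^f}\setminus\FF_2$ and $f$ is odd.
\end{proof}

\section{Examples of fields $K$}\label{s4}

\subsection{Fields of small degree}

\begin{proof}[Proof of Theorem~\ref{main}]
If $K$ has a prime of norm $2$, then every solution has $2\mid abc$. So the general statement follows from Theorems~\ref{even} and~\ref{odd}.

A field of degree $3$ or $5$ has a prime above $3$ with odd ramification index at most $5$, so it satisfies Assumption~\ref{ass}. Suppose it has no prime of norm $2$. Then $2$ is either inert or the product of two primes of degrees $2$ and $3$. Theorem~\ref{odd} applies with $f=3$ or $5$.
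\end{proof}

The same argument covers every totally real field of degree $7$, unless $2\mathcal O_K=\mathfrak P_1^2\mathfrak P_2$ with residue degrees $2$ and $3$. In arbitrary degree, Theorem~\ref{main} covers every totally real field with a prime of norm $2$ in which $3$ is unramified.

\subsection{Exponents $p\equiv2\pmod 3$}

By \cite[\S4]{DG}, the fields considered there have odd degree and exactly one prime above $3$ with odd ramification index, and this prime has norm $3$. So the following version of Pomey's argument contains the main theorem of \cite{DG}. The Hilbert symbol it uses also appears in \cite{CES}.

\begin{prop}\label{pomey}
Let $K$ be totally real of odd degree. Suppose that every prime above $3$ with odd ramification index has norm $3$. Then \eqref{fermat} has no non-trivial solution for large $p\equiv2\pmod3$.
\end{prop}
\begin{proof}
Write $x^p+y^p=1$ and $t=x^p$. The element
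\[ P=\frac{1-(xy)^p}{1-xy}=\frac{t^2-t+1}{1-xy} \]
is totally positive. Let $v$ be inert in $K(\omega)$. If $v(xy)<0$, then $v(P)=(p-1)v(xy)$ is even. If $v(P)>0$, then $t^2-t+1\equiv0$, so $v\mid3$. For large $p$ this gives $xy\equiv1$ and $P\equiv p$, a contradiction. Hence $(P,-3)_v=1$ at every place except those above $3$ with odd ramification index.

At those places $t\equiv-1$, by Lemma~\ref{frey}. So $xy\equiv1$ and $P\equiv p\equiv-1$, which gives $(P,-3)_v=-1$. Their number is odd, contradicting the product formula.
\end{proof}

\end{document}
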